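# Max-Cut in golden-ratio time, and below 2ⁿ in polynomial space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give three randomized exact algorithms for Boolean constraint optimization with $n$ variables, any number of constraints, and arbitrary weights written in binary. The first solves Max-Cut and Max-2-SAT in time $O^*((2-\varepsilon)^n)$ and polynomial space, which answers a question open since 2004. The second solves them in time $O^*(1.619^n)$ and exponential space. The third solves Max-3-SAT in time $O^*(1.903^n)$. None uses fast matrix multiplication.

## 1. Introduction

In the problem **Min-$d$** we are given a multilinear polynomial $f$ of degree at most $d$, with rational coefficients, and must find a minimizer in $\{\pm1\}^n$. Min-2 includes weighted Max-Cut, Max-2-SAT, Boolean Max 2-CSP and Ising ground states. Min-3 includes weighted Max-3-SAT. The notation $O^*$ hides factors polynomial in the input size.

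### Previous results

*Polynomial space.* Gaspers and Sorkin [1] solve Max $(r,2)$-CSP with $M$ constraints in time $r^{9M/50+o(M)}$ by branching on separators; see Gaspers [2] for recent improvements. Such bounds give nothing on dense instances. Whether Max-2-SAT or Max-Cut can be solved in time $O^*((2-\varepsilon)^n)$ and polynomial space has been open since 2004 [3, 4], even without weights. Kutzkov [5] records it as open in October 2026. Swernofsky and Xu [6] obtain such a bound for semi-random instances.

*Degree 2, exponential space.* Williams [3] achieves time $2^{\omega n/3+o(n)}$ for small integer weights. OpenAI's bound $\omega\le 9/4$ [7] makes this $O(1.682^n)$. For arbitrary weights, his reduction and the shortest-paths algorithm of Alman and Vassilevska Williams [8] give $O^*(2^{0.9994n})$.

*Degree 3.* Time $(2-\varepsilon)^n$ for Max-3-SAT was obtained in November 2026 through hyperclique detection [9, 10, 11]. The explicit bound we know from this work is $O(2^{0.99n})$, due to Chan, Itakura, Ma and Yu [9].

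The recently announced subexponential $k$-SAT algorithms apply to sparse instances of these problems. To our knowledge they do not give the exact optimum of dense ones; see [12].

### New results

All algorithms succeed with probability at least $2/3$ on every input.

**Theorem 1.** There is an absolute constant $\varepsilon>0$ such that Min-2 can be solved in time $O^*((2-\varepsilon)^n)$ and polynomial space.

**Theorem 2.** Let $\varphi=(1+\sqrt5)/2$. For every $\delta>0$, Min-2 can be solved in time $O^*((\varphi+\delta)^n)$, and in particular in time $O^*(1.619^n)$.

**Theorem 3.** For every $\delta>0$, Min-3 can be solved in time $O^*((\sqrt{2+\varphi}+\delta)^n)$, and in particular in time $O^*(1.903^n)\le O^*(2^{0.929n})$.

Williams's algorithm would need $\omega<2.09$ to match Theorem 2, even without weights.

Theorem 1 also solves Max $(r,2)$-CSP, for every $r\ge2$ and every constraint graph, in polynomial space and time $O^*(((1-\varepsilon/2)r)^n)$. To see this, restrict each variable to two random values. A fixed optimum survives with probability $(2/r)^n$.

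### The idea

For $D\subseteq[n]$, let $x^D$ be $x$ with the signs in $D$ flipped. We use two facts.

- If $D$ is uniformly random, then $x^D$ is uniform for every fixed $x$.
- In $f(x)+f(x^D)$, every monomial with an odd number of variables in $D$ cancels.

Let $x^*$ be a minimizer, and suppose the set $T=\{f\le\theta\}$ has density $p$. With probability $p$ over $D$, the point $x^*$ satisfies
$$f(x)+f(x^D)\le f(x^*)+\theta .$$
No value of $f$ is below $f(x^*)$, so this inequality forces both $x$ and $x^D$ into $T$. Its solutions therefore have average density at most $p^2$. Hence $1/p$ choices of $D$ produce only about $p2^n$ candidates, which probably include $x^*$.

For quadratic $f$, the left side is a sum of two independent instances, one on $D$ and one on its complement. So we get the splitting that [1] obtains from a separator, without needing a separator.

The change of variables is the duplicate-variable device of Ising correlation inequalities [13]. Its use here resembles the representation technique for Subset Sum [14]. Theorem 1 also uses low-space collision finding, as Bansal, Garg, Nederlof and Vyas [15] did for Subset Sum. Other borrowed ideas are credited where they occur.

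## 2. Conventions

Our minimization algorithms output the best assignment they evaluate. We may therefore guess a parameter from polynomially many values by trying each under a time limit. By Markov's inequality, constant success probability in expected time $T$ gives constant success probability in time $O(T)$. Repetition then reduces the error exponentially. We assume $n$ is larger than a suitable constant.

**Lemma 4.** To solve Min-$d$, we may assume that the coefficients are integers and that $m=\min f$ is given. This costs a polynomial factor in time and preserves polynomial space.

*Proof.* Clear denominators. Obtain $f^{(j)}$ by dividing each coefficient by $2^j$ and rounding toward zero. Then $f^{(0)}=f$, and $f^{(j)}=0$ once $j$ exceeds the bit length. Pointwise, $|f^{(j)}-2f^{(j+1)}|\le(n+1)^d$. So $\min f^{(j+1)}$ leaves only polynomially many candidates for $\min f^{(j)}$. Try them all, and proceed downward in $j$. ∎

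## 3. Proof of Theorems 2 and 3

For a function $h\ge0$ on the cube, put
$$Z(h)=\sum_x2^{-h(x)},\qquad h_D(x)=h(x)+h(x^D).$$
A procedure **lists $h$ with overhead $T$** if it runs in expected time $O^*(T+Z(h))$ and outputs a list in which every $x$

- appears with probability $\Omega(2^{-h(x)})$, and
- appears $O(2^{-h(x)})$ times in expectation.

The implied constants depend only on the procedure.

Say that **degree $d$ has base $b$** if Min-$d$ can be solved in time $O^*(b^n)$ and nonnegative polynomials of degree at most $d$ can be listed with overhead $b^n$. Every degree has base 2: scan the cube, and keep $x$ with probability $2^{-\lfloor h(x)\rfloor}$.

The procedures below call Monte Carlo subroutines for minimization and estimation. We analyze them as if these calls never erred. This is harmless, because the final algorithm is stopped after $O^*(2^n)$ steps, so polynomially many repetitions per call make the probability of any error $o(1)$. The nesting depth is constant, so all bit lengths remain polynomial.

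**Lemma 5.** Let $2\le B\le4$. Suppose that for every nonnegative $h$ of degree at most $d$ and every $D$, we can list $h_D$ with overhead $T_D$, where $\sum_DT_D=O(B^n)$. Then degree $d$ has base $b=\sqrt B$.

*Proof.* Note that $2^n/b^n\le b^n$. We first show how to list a given $h\ge0$.

*Step 1: rescale.* We find $\beta\in(0,1]$ such that $g=\beta h$ satisfies
$$\Omega(b^n)\le Z(g)\le O(b^n+Z(h)),\tag{1}$$
together with a constant-factor estimate of $Z(g)$.

Let $\beta_j=(1-1/n)^j$ and $Z_j=Z(\beta_jh)$. Jensen's inequality gives $Z_{j+1}\le2Z_j^{1-1/n}$. Put
$$\tilde Z_j=\sum_x2^{-\lfloor\beta_jh(x)\rfloor}\in[Z_j,2Z_j].$$
By a Chernoff bound, $O^*(2^n/b^n)$ samples give an estimate $\hat Z_j$ with
$$|\hat Z_j-\tilde Z_j|\le\tfrac14\max(\tilde Z_j,b^n).$$

Take $\beta=\beta_j$ for the first $j\ge0$ with $\hat Z_j\ge b^n/2$. This $j$ is polynomially bounded, since $\tilde Z_j=2^n$ once $\beta_j\max h<1$. We have $Z_j=\Omega(b^n)$ and $\hat Z_j=\Theta(Z_j)$. If $j=0$, then $Z_j=Z(h)$. Otherwise $Z_{j-1}\le b^n$, so $Z_j\le2b^n$. This proves (1).

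*Step 2: pair.* Make $\lceil2^n/\hat Z_j\rceil=\Theta(2^n/Z(g))$ independent trials. In each, draw $D$ uniformly and list $g_D$. For every $x$,
$$\mathbb E_D\,2^{-g_D(x)}=2^{-g(x)}\,Z(g)/2^n.\tag{2}$$
So over all trials, $x$ appears $O(2^{-g(x)})$ times in expectation. It appears at least once with probability at least $1-\exp(-\Omega(2^{-g(x)}))$. This is $\Omega(2^{-g(x)})$ because $g\ge0$.

Summing (2) over $x$ gives $\mathbb E_DZ(g_D)=Z(g)^2/2^n$. By (1), the expected time is
$$O^*\!\left(\frac{2^n}{Z(g)}\cdot\frac{B^n+Z(g)^2}{2^n}\right)=O^*(b^n+Z(h)).$$

*Step 3: thin.* Keep each occurrence of $x$ with probability $2^{-\lfloor h(x)-g(x)\rfloor}$. The result lists $h$ with overhead $b^n$.

*Minimization.* By Lemma 4, let $f$ be integer-valued with known minimum $m$. Put $h=(n+1)(f-m)$. Non-minimizers contribute at most $1/2$ to $Z(h)$ in total. If $Z(h)\le2b^n$, listing $h$ finds a minimizer with constant probability in expected time $O^*(b^n)$. Otherwise there are at least $b^n$ minimizers, and $O(2^n/b^n)$ uniform samples find one with constant probability. Run both methods under a time limit. ∎

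**Proof of Theorem 2.** Suppose degree 2 has base $b\in[1,2]$, and let $h\ge0$ be quadratic. Write $x=(y,z)$, where $y$ consists of the coordinates in $D$. All mixed monomials cancel in $h_D$. By minimizing each side, we can write
$$h_D(y,z)=h_1(y)+h_2(z)+\mu,\qquad\min h_1=\min h_2=0 .$$
Here $\mu=\min h_D\ge0$.

With probability $2^{-\lfloor\mu\rfloor}$, list $h_1$ and $h_2$ independently and output the Cartesian product of the two lists. Otherwise output nothing. Both conditions on the output hold for $h_D$.

Since $Z(h_1),Z(h_2)\ge1$, the expected time is
$$O^*\big(b^{|D|}+b^{n-|D|}+2^{-\mu}Z(h_1)Z(h_2)\big),$$
and the last term equals $Z(h_D)$. The overheads sum over $D$ to $2(1+b)^n$. By Lemma 5, degree 2 has base $\sqrt{1+b}$.

Starting from $b=2$, the iterates of $b\mapsto\sqrt{1+b}$ decrease to $\varphi$. The sixth is below $1.6184$. ∎

**Proof of Theorem 3.** Let $h\ge0$ be cubic, and let degree 2 have base $b$. Every monomial of $h_D$ has zero or two variables in $D$. So for each fixed $z$, the function $y\mapsto h_D(y,z)$ is a nonnegative quadratic. Listing it for every $z$ lists $h_D$ with overhead $2^{n-|D|}b^{|D|}$.

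These overheads sum to $(2+b)^n$. By Lemma 5, degree 3 has base $\sqrt{2+b}$. Take $b$ close to $\varphi$. ∎

## 4. Proof of Theorem 1

We can no longer store the two lists. When we search their product, we save time only in the outer loop, and this roughly breaks even with exhaustive search. We show that one of three further savings is always available.

### 4.1 Setup and the first saving

Apply Lemma 4, drop the constant term, and multiply the linear terms by one new variable. We may then assume $f=\sum_{i<j}w_{ij}x_ix_j$, with integer coefficients and known minimum $m$. Fix a minimizer $x^*$ and put
$$p(t)=\Pr_x[f(x)\le m+t].$$
If $p(0)\ge2^{-n/20}$, random sampling suffices. Otherwise let $t_0$ be the least of $1,2,4,\dots$ with $p(t_0)\ge2^{-n/20}$. Then $p(t_0/2)<2^{-n/20}$.

We work with a power of two $t\ge t_0$. The algorithm guesses $t$, and guesses $p(t)$ within a factor of two.

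Call $D$ *balanced* if $n/3\le|D|\le2n/3$. With $y\in\{\pm1\}^D$ and $z\in\{\pm1\}^{\bar D}$, write
$$f(y,z)=f_1(y)+f_2(z)+y^{\mathsf T}Wz .$$
Define
$$R_D=\{x:f(x)+f(x^D)\le2m+t\}=\{(y,z):f_1(y)+f_2(z)\le m+t/2\},$$
and let $r_D=|R_D|/2^n$. For uniform $D$,
$$\Pr[D\text{ balanced and }x^*\in R_D]\ge p(t)/2,\qquad\mathbb E\,r_D\le2p(t)p(t/2).\tag{3}$$
For the first bound, $\Pr[x^*\in R_D]=p(t)$, and $D$ is unbalanced with probability at most $2e^{-n/18}=o(p(t))$. For the second, take $x$ uniform, so that $x$ and $x^D$ are independent. If $x\in R_D$, then both have value at most $m+t$, and one has value at most $m+t/2$.

From now on $D$ is balanced.

**Rectangles.** Order $\{\pm1\}^D$ as $y_1,y_2,\dots$ by increasing $f_1$, breaking ties lexicographically. For $0\le i\le|D|$, let
$$U_i=\{y_j:2^i\le j<2^{i+1}\},\qquad V_i=\{z:(y_{2^i},z)\in R_D\}.$$
The rectangles $U_i\times V_i$ cover $R_D$. Each has density at most $r_D$, because $\{y_1,\dots,y_{2^i}\}\times V_i\subseteq R_D$.

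Binary search with counting finds the points $y_{2^i}$ in time $O^*(2^{2n/3})$ and polynomial space. They give polynomial-time membership tests for $U_i$ and $V_i$, and a further scan gives their sizes.

**Plain search.** Suppose a rectangle has sides of densities $\alpha_1,\alpha_2$ in their respective cubes, with polynomial-time membership tests. Scan the cube of side $j$, and for each member of that side evaluate $f$ on all its completions. This visits the whole rectangle in time $O^*(2^{2n/3}+\alpha_j2^n)$. For the sparser side, $\alpha_j\le\sqrt{\alpha_1\alpha_2}$.

Now draw $\Theta(1/p(t))$ sets $D$, and for each balanced one search all its rectangles. By (3) and Jensen's inequality, this finds $x^*$ with constant probability in expected time
$$O^*\Big(2^{3n/4}+2^n\sqrt{p(t/2)/p(t)}\Big).\tag{4}$$

It remains to treat the case where $p$ grows slowly.

**Proposition 6.** There are absolute constants $C\ge1$ and $\varepsilon_1>0$ with the following property. If $p(Ct_0)\le2^{-n/40}$, then a minimizer can be found in time $O^*(2^{(1-\varepsilon_1)n})$ and polynomial space.

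This implies Theorem 1. Indeed, suppose $p(Ct_0)>2^{-n/40}$, and let $\ell=\lceil\log_2C\rceil$. The ratios $p(t/2)/p(t)$ for $t=t_0,2t_0,\dots,2^\ell t_0$ have product at most $2^{-n/40}$. One of them is at most $2^{-n/(40(\ell+1))}$, and then (4) gives an exponential saving.

The rest of this section proves Proposition 6, with $t=t_0$. Fix
$$\gamma=10^{-7},\qquad\eta=\gamma/24,$$
and an integer $q$ with $1+8000/q\le2^\eta$ and $1-1/q\ge2^{-\eta}$.

### 4.2 Factoring the interaction

A *box* is an axis-parallel cube. A *random grid of width $w\in\mathbb N$* assigns $v\in\mathbb R^k$ to
$$\operatorname{cell}(v)=\lfloor(v+\xi)/w\rfloor,$$
where $\xi$ is uniform in $\{0,\dots,w-1\}^k$. For an integer $s\le w$, a closed interval of length $s$ meets two one-dimensional cells with probability $s/w$, and otherwise meets one. Hence:

- **(G1)** A box of side $s$ meets $(1+s/w)^k$ cells in expectation.
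- **(G2)** Two points at $\ell_\infty$-distance at most $s$ share a cell with probability at least $(1-s/w)^k$.

We will need to enumerate the cells met by a linear image of a subset of $\{\pm1\}^D$ or $\{\pm1\}^{\bar D}$. This can be done in lexicographic order, in polynomial space, with one scan of cost $O^*(2^{2n/3})$ per cell.

For a convex body $K$, let $\operatorname{Cov}(K)$ be the covariance of its uniform distribution, and let $K^\circ$ be its polar. The next lemma is proved in Section 5.

**Lemma 7.** For every $\eta>0$ there is an integer $\lambda\ge1$ such that the following holds for all large $k$. If $K\subset\mathbb R^k$ is an origin-symmetric convex body with $I\preceq\operatorname{Cov}(K)\preceq2I$, then each of $K$ and $kK^\circ$ can be covered by $2^{\eta k}$ boxes of side $\lambda$.

We also use the standard rounding algorithm for convex bodies [16, 17]. Its input is a linear optimization oracle for a body $K_0\subset\mathbb R^k$ lying between balls of known radii $r<R$ about the origin. In time polynomial in $k$ and $\log(R/r)$, it computes an invertible rational matrix $A$. With probability at least $0.9$, this matrix satisfies $I\preceq\operatorname{Cov}(AK_0)\preceq2I$.

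Assume $R_D\ne\emptyset$, and put $k=|D|$. Let $P_1$ and $P_2$ be the projections of $R_D$ to the $y$ and $z$ coordinates. They are sublevel sets of $f_1$ and $f_2$.

**Lemma 8.** In time $O^*(2^{2n/3})$ and polynomial space, we can compute rational matrices $A_1,A_2$ with $k$ rows such that
$$y^{\mathsf T}Wz=\frac{\lambda^2t}{k}\langle A_1y,A_2z\rangle\quad\text{for all }y,z.\tag{5}$$
With probability at least $0.9$, each of $A_1P_1$ and $A_2P_2$ can be covered by $2^{\eta n}$ unit boxes.

*Proof.* Since $f(\pm y,z)\ge m$, we always have
$$|y^{\mathsf T}Wz|\le f_1(y)+f_2(z)-m .$$
In particular $\min f_1+\min f_2\ge m$. For $y\in P_1$ and $z\in P_2$, it follows that
$$f_1(y)+f_2(z)\le2(m+t/2)-\min f_1-\min f_2\le m+t .$$
Thus $|y^{\mathsf T}Wz|\le t$ on $P_1\times P_2$.

Let $K_0$ be the convex hull of $P_1$ and the vectors $\pm e_i/(1+\sum_{a,b}|W_{ab}|)$. It is full-dimensional, and it is symmetric because $f_1$ is even. Since $t\ge1$, we have $WP_2\subseteq tK_0^\circ$.

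Linear optimization over $K_0$ takes one scan. Compute $A$ by the rounding algorithm, and set
$$A_1=\frac1\lambda A,\qquad A_2=\frac{k}{\lambda t}A^{-\mathsf T}W .$$
Then (5) holds. For $K=AK_0$, we have $\lambda A_1P_1\subseteq K$ and $\lambda A_2P_2\subseteq kK^\circ$. Apply Lemma 7. ∎

### 4.3 A dichotomy

Let $A$ be $A_1$ or $A_2$, with ordered column set $S$. For $S'\subseteq S$, let $A_{S'}$ be the corresponding submatrix. Define
$$\kappa(S')=\Pr\big[\|A_{S'}(u-u')\|_\infty\le q^2\big],$$
where $u,u'\in\{\pm1\}^{S'}$ are independent and uniform. Call $A$ **spread** if $S$ splits into a prefix $S_1$ and a suffix $S_2$ with $\kappa(S_1),\kappa(S_2)\le2^{-\gamma n}$.

The next proof adapts the iterated-sumset argument of Nederlof, Pawlewicz, Swennenhuis and Węgrzycki [18] and of Jain, Sah and Sawhney [19].

**Lemma 9.** If $A$ is not spread, then with probability $1-o(1)$ the set $A\{\pm1\}^S$ meets at most $2^{n/250}$ cells of a random grid of width $q^3$.

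*Proof.* We have $\kappa(\emptyset)=1$. Adding a column decreases $\kappa$ by at most a factor of two, since the two new signs agree with probability $1/2$.

Let $S_1$ be the shortest prefix with $\kappa(S_1)\le2^{-\gamma n}$, or all of $S$ if there is none. Then $\kappa(S_1)\ge2^{-\gamma n-1}$. Since $A$ is not spread, the remaining suffix has $\kappa(S_2)>2^{-\gamma n}$.

By averaging, for each $i$ at least a $\kappa(S_i)$ fraction of the points $A_{S_i}u$ lie within distance $q^2$ of a single point. The product of these two sets of assignments is a set $Q\subseteq\{\pm1\}^S$ of density $\sigma\ge2^{-2\gamma n-1}$. Its image $AQ$ has $\ell_\infty$-diameter at most $4q^2$.

Put $j=1000$, and let $Q_j=Q+\dots+Q$ with $j$ summands. Choose a maximal set $\mathcal N\subseteq\{\pm1\}^S$ whose images under $A$ are pairwise more than $4jq^2$ apart. The sets $r+Q_j$, for $r\in\mathcal N$, are then disjoint.

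Let $\mu_j$ be the law of a sum of $j$ independent uniform sign vectors, so that $\mu_j(Q_j)\ge\sigma^j$. For every sign vector $r$,
$$\sum_{s\in\operatorname{supp}\mu_j}\frac{\mu_j(s)^2}{\mu_{j+1}(s+r)}=\Big(1+\frac1{j+1}\Big)^{|S|}.$$
To check this, it suffices to consider one coordinate with $r=1$. If $s$ is a sum with $i$ plus signs, then $\mu_j(s)/\mu_{j+1}(s+1)=2(i+1)/(j+1)$. The mean of this ratio under $\mu_j$ is $(j+2)/(j+1)$.

Cauchy–Schwarz now gives
$$\sigma^{2j}\le\mu_j(Q_j)^2\le\mu_{j+1}(r+Q_j)\,e^{n/(j+1)} .$$
Summing over $r\in\mathcal N$ yields $|\mathcal N|\le\sigma^{-2j}e^{n/(j+1)}\le2^{0.002n}$.

By maximality, $|\mathcal N|$ boxes of side $8000q^2$ cover $A\{\pm1\}^S$. By (G1), the expected number of cells met is at most $2^{(0.002+\eta)n}$. Apply Markov's inequality. ∎

### 4.4 The second saving: few cells

Set $C=4\lambda^2q^6$, and recall the hypothesis $p(Ct)\le2^{-n/40}$.

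**Lemma 10.** Suppose each of $A_1\{\pm1\}^D$ and $A_2\{\pm1\}^{\bar D}$ meets at most $2^{n/250}$ cells of a given grid of width $q^3$. Then we can find a minimizer in time $O^*(2^{0.996n})$ and polynomial space, whether or not $x^*\in R_D$.

*Proof.* Enumerate all pairs of cells, one for each side. Let $U$ and $V$ be their preimages, and pick $y_0\in U$ and $z_0\in V$. Define
$$g_1(y)=f_1(y)+y^{\mathsf T}Wz_0,\qquad g_2(z)=f_2(z)+y_0^{\mathsf T}W(z-z_0).$$
Put $E=\lambda^2q^6t$. By (5), on $U\times V$,
$$|f(y,z)-g_1(y)-g_2(z)|=|(y-y_0)^{\mathsf T}W(z-z_0)|\le E .$$
Compute $m_1=\min_Ug_1$ and $m_2=\min_Vg_2$, which satisfy $m_1+m_2\ge m-E$. Let
$$U'=\{y\in U:g_1(y)+m_2\le m+E\},\qquad V'=\{z\in V:m_1+g_2(z)\le m+E\}.$$

Every minimizer of $f$ that lies in $U\times V$ lies in $U'\times V'$. On $U'\times V'$ we have $g_1+g_2\le m+3E$, and so $f\le m+4E=m+Ct$. This rectangle therefore has density at most $2^{-n/40}$. Plain search visits it in time $O^*(2^{n-n/80})$.

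There are at most $2^{n/125}$ pairs of cells, and $1-1/80+1/125<0.996$. ∎

### 4.5 The third saving: collisions

We use the Element Distinctness algorithm of Chen, Jin, Williams and Wu [20], in the form given by Lyu and Zhu [21, Theorem 1]. It takes random access to $N$ integers in $[\operatorname{poly}(N)]$. If two are equal, it reports such a pair with high probability. It uses time $N^{3/2}\operatorname{polylog}N$ and space $\operatorname{polylog}N$, and needs no random oracle.

**Lemma 11 (fast scan).** Let $A\in\{A_1,A_2\}$ have column set $S$, and let $c\in\mathbb Z^k$. There is a polynomial-space procedure that outputs points of $\{\pm1\}^S$ in total time $O^*(2^{|S|-\gamma n/4+\eta n})$. If $A$ is spread, then any given $y^*$ with $\|Ay^*-c\|_\infty\le q$ is output with probability at least $1/2$.

*Proof.* Try every split of $S$ into a prefix and a suffix. Consider a split $S_1,S_2$ witnessing that $A$ is spread, and write $y^*=(u^*,v^*)$. Put $\kappa_0=2^{-\gamma n}$ and $N=\lfloor\kappa_0^{-1/2}/10\rfloor$.

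One round works as follows.

1. Draw a grid of width $q^2$. Define $\phi(u)=\operatorname{cell}(A_{S_1}u)$ and $\psi(v)=\operatorname{cell}(c-A_{S_2}v)$.
2. Draw 3-wise independent uniform $u_1,\dots,u_N\in\{\pm1\}^{S_1}$. Independently, draw such a sequence $v_1,\dots,v_N\in\{\pm1\}^{S_2}$. Store only their seeds, which have polynomial length.
3. Form the implicit list $\phi(u_1),\dots,\phi(u_N),\psi(v_1),\dots,\psi(v_N)$. Hash its entries to $[N^3]$ with a universal hash function, and run Element Distinctness.
4. If the reported pair comes from some $u_i$ and $v_l$, output $(u_i,v_l)$.

By (G2), $\phi(u^*)=\psi(v^*)$ with probability at least $2^{-\eta n}$. Fix a grid for which this holds.

Both $\phi$ and $\psi$ have collision probability at most $\kappa_0$. Consequently each takes any given value with probability at most $\sqrt{\kappa_0}$. By Cauchy–Schwarz, $\Pr[\phi(u)=\psi(v)]\le\kappa_0$ as well.

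Condition on $u_i=u^*$ and $v_l=v^*$. The other entries remain pairwise independent. The probability of any further equality in the list is at most
$$2N\sqrt{\kappa_0}+2N^2\kappa_0<1/4 .$$
The events that $(u_i,v_l)=y^*$ and that this is the only equal pair are disjoint for different $(i,l)$. So one of them occurs with probability at least $\frac34N^22^{-|S|}$. Hashing creates a new equality with probability $O(1/N)$.

A round thus outputs $y^*$ with probability $\Omega(2^{-\eta n}N^22^{-|S|})$, and costs $O^*(N^{3/2})$. Run $O(2^{\eta n+|S|}/N^2)$ rounds. ∎

### 4.6 Proof of Proposition 6

Put $G=2^{\gamma n/8}$. Perform $\Theta(1/p(t))$ independent trials of the following.

1. Draw $D$. End the trial if $D$ is unbalanced or $R_D$ is empty. Otherwise compute the rectangles $U_i\times V_i$ and the matrices $A_1,A_2$.
2. Draw a grid of width $q^3$. If the hypothesis of Lemma 10 holds, apply that lemma and stop the whole algorithm.
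3. Draw a grid of width $q$. End the trial if $A_1P_1$ or $A_2P_2$ meets more than $10\cdot2^{2\eta n}$ of its cells.
4. For each rectangle $U_i\times V_i$, with side densities $\alpha_1,\alpha_2$, do the following.
   - If $\alpha_1\le\alpha_2/G$, run plain search from the side $U_i$.
   - Otherwise, loop over the lower corners $c$ of the width-$q$ cells met by $A_1P_1$. For each $c$ and each $z\in V_i$, run the fast scan for $(A_1,c)$, and evaluate $f(y,z)$ on every output $y$.
5. Repeat step 4 with the two sides exchanged.

*Correctness.* By (3), with constant probability some trial has a balanced $D$ with $x^*\in R_D$, unless step 2 has already solved the instance. In that trial, the covering conclusion of Lemma 8 holds with probability at least $0.9$.

If neither matrix is spread, then by Lemma 9, step 2 solves the instance with probability $1-o(1)$. If one is spread, the trial passes step 3 with probability at least $0.8$, by (G1) and Markov's inequality. Then step 4 or step 5 evaluates $x^*$ with probability at least $1/2$, by Lemma 11.

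*Time.* Lemma 10 is applied at most once. The cell counts in steps 2 and 3 stop as soon as their limits are exceeded. All preparation and outer scanning in a trial therefore costs $O^*(2^{0.7n})$.

Since $3\eta-\gamma/4=-\gamma/8$, the remaining cost of a rectangle in step 4 is
$$O^*\big(2^n\min(\alpha_1,\alpha_2/G)\big)\le O^*\big(2^n\sqrt{r_D/G}\big).$$
The same bound holds in step 5. By (3), $\mathbb E\sqrt{r_D}\le\sqrt2\,p(t)$. The total expected time is thus
$$O^*\big(2^{0.996n}+2^{3n/4}+2^{n-\gamma n/16}\big).$$

*Space.* We store only loop counters, thresholds, seeds, the two matrices, and the workspace of polynomial-space subroutines. ∎

## 5. Proof of Lemma 7

This is a covering estimate in the tradition of V. Milman's $M$-ellipsoids. Related estimates for isotropic bodies are due to Giannopoulos and E. Milman [22]. We derive it from two known theorems.

- **Slicing theorem** (Klartag and Lehec [23], building on work of Guan). An even log-concave probability density on $\mathbb R^j$ with covariance $\Sigma$ is bounded by $C_0^j/\sqrt{\det\Sigma}$, where $C_0$ is absolute.
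- **Blaschke–Santaló inequality.** A symmetric convex body $F\subset\mathbb R^j$ satisfies $\operatorname{vol}(F)\operatorname{vol}(F^\circ)\le(2\pi e/j)^j$.

Let $L=kK^\circ$. Let $s_1\ge\dots\ge s_k$ be the standard deviations of its uniform distribution along its principal axes, and use those axes as coordinates. Put
$$\mathcal E=\Big\{v:\sum_i v_i^2/s_i^2\le4k\Big\},\qquad L'=L\cap\mathcal E,\qquad K'=\{u\in K:\|u\|_2^2\le4k\}.$$
By Markov's inequality, $K'$ and $L'$ contain at least half the volume of $K$ and $L$ respectively.

**Claim.** There is an absolute $C_1>1$ with the following property. If $1\le j\le k$, $\tau\ge1$, and $s_i\le\tau$ for all $i>j$, then
$$\prod_{i=1}^k\max(1,s_i/\tau)\le(C_1k/j)^j .$$

*Proof.* Let $\Pi$ project onto the first $j$ coordinates. Marginals of uniform distributions on convex bodies are log-concave. The slicing theorem therefore gives
$$\operatorname{vol}(\Pi K')\ge\tfrac12C_0^{-j},\qquad\operatorname{vol}(\Pi L')\ge\tfrac12C_0^{-j}\prod_{i\le j}s_i .$$

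Let $H$ be the $j\times j$ diagonal matrix with entries $\max(1,\tau/s_i)$. For $u\in K'$ and $v\in L'$, write
$$\langle\Pi u,H\Pi v\rangle=\langle u,v\rangle+\langle u,a\rangle,$$
where $a_i=(H_{ii}-1)v_i$ for $i\le j$, and $a_i=-v_i$ for $i>j$. In both cases $|a_i|\le\tau|v_i|/s_i$, so $\|a\|_2\le2\tau\sqrt k$. Hence
$$|\langle\Pi u,H\Pi v\rangle|\le k+4\tau k\le5\tau k .$$

Thus $H\Pi L'\subseteq5\tau k(\Pi K')^\circ$. The Blaschke–Santaló inequality yields
$$\tfrac14C_0^{-2j}\prod_{i\le j}\max(s_i,\tau)\le(10\pi e\,\tau k/j)^j .$$
Dividing by $\tau^j$ proves the claim. ∎

First apply the claim with $j=k$ and $\tau=1$, which gives $\prod_i\max(1,s_i)\le C_1^k$. For a constant $\theta\in(0,1)$, put $j=\lceil\theta k\rceil$ and $\tau=C_1^{1/\theta}$. It follows that $s_i\le\tau$ for all $i>j$. Apply the claim again. For small enough $\theta$ and large $k$,
$$\prod_i\max(1,s_i/\tau)\le(C_1/\theta)^{\theta k+1}\le2^{\eta k/4}.\tag{6}$$

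Next we use a volume bound. If $F'\subseteq F$ are symmetric convex bodies and $\rho\ge1$, then $F$ is covered by at most
$$(1+2/\rho)^k\operatorname{vol}(F)/\operatorname{vol}(F')\tag{7}$$
translates of $\rho F'$. Indeed, take a maximal set of points $a\in F$ whose pairwise differences lie outside $\rho F'$. The sets $a+\rho F'$ cover $F$. The sets $2a/\rho+F'$ are disjoint and lie in $(1+2/\rho)F$.

Choose $\rho\ge1$ with $(1+2/\rho)^2\le2^{\eta/4}$. Let $\mathcal E'\subseteq\mathcal E$ be the ellipsoid with semi-axes $2\sqrt k\min(s_i,\tau)$. By (6), $\operatorname{vol}(\mathcal E)/\operatorname{vol}(\mathcal E')\le2^{\eta k/4}$.

Apply (7) to $L'\subseteq L$ and then to $\mathcal E'\subseteq\mathcal E$. This covers $L$ by $2\cdot2^{\eta k/2}$ Euclidean balls of radius $\sigma\sqrt k$, where $\sigma=2\tau\rho^2$. Applying (7) to $K'\subseteq K$ gives the same conclusion for $K$.

Finally we cover each ball by boxes, in the original coordinates. If $\|v\|_2\le\sigma\sqrt k$, then $\|v\|_1\le\sigma k$. Round $2v/\lambda$ toward zero to an integer vector $g$. With $\alpha=2\sigma/\lambda<1$, we have
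$$\|v-\lambda g/2\|_\infty\le\lambda/2,\qquad\|g\|_1\le\alpha k .$$
The number of such $g$ is at most
$$\alpha^{-\alpha k}\sum_{g\in\mathbb Z^k}\alpha^{\|g\|_1}=\Big(\alpha^{-\alpha}\,\frac{1+\alpha}{1-\alpha}\Big)^k,$$
which is at most $2^{\eta k/4}$ for a large enough constant $\lambda$. In total, $2\cdot2^{3\eta k/4}\le2^{\eta k}$ boxes of side $\lambda$ suffice. This proves Lemma 7 and completes the proof of Theorem 1. ∎

## 6. Limitations

The constant $\varepsilon$ in Theorem 1 is very small, and we have not optimized it. All three algorithms are randomized, and those of Theorems 2 and 3 use exponential space. The method does not directly reach degree 4, because flipping $D$ does not cancel monomials with four variables in $D$.

## References

1. S. Gaspers, G. B. Sorkin. Separate, Measure and Conquer: faster polynomial-space algorithms for Max 2-CSP and counting dominating sets. *ACM Trans. Algorithms*, 2017.
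2. S. Gaspers. Path decompositions of sparse graphs via Gaussian sweeps and faster exponential algorithms. arXiv:2611.05146.
3. R. Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. *Theoret. Comput. Sci.*, 2005 (ICALP 2004).
4. G. J. Woeginger. Space and time complexity of exact algorithms: some open problems. IWPEC 2004.
5. K. Kutzkov. Accumulating pruning constraints: new exact polynomial-space algorithms for Max 2-SAT. arXiv:2610.39992.
6. J. Swernofsky, C. Xu. Semi-random MAX-$k$-CSP in $(2-\epsilon)^n$ time. arXiv:2612.10895.
7. OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, 2026.
8. J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
9. T. M. Chan, R. Itakura, Z. Ma, Y. Yu. The 3-uniform hyperclique hypothesis is false. arXiv:2611.06813.
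10. N. Fischer. The hyperclique hypothesis is false. arXiv:2611.03880.
11. J. Alman, B. Li, N. Pant, K. Pratt, R. Williams. Finding hypercliques faster than brute force. arXiv:2611.05082.
12. R. Majdoddin. Lowered crossover points of Anthropic's subexponential 3-SAT algorithm. arXiv:2610.41622.
13. J. Ginibre. General formulation of Griffiths' inequalities. *Comm. Math. Phys.*, 1970.
14. N. Howgrave-Graham, A. Joux. New generic algorithms for hard knapsacks. EUROCRYPT 2010.
15. N. Bansal, S. Garg, J. Nederlof, N. Vyas. Faster space-efficient algorithms for Subset Sum, $k$-Sum, and related problems. *SIAM J. Comput.*, 2018.
16. M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
17. R. Kannan, L. Lovász, M. Simonovits. Random walks and an $O^*(n^5)$ volume algorithm for convex bodies. *Random Structures Algorithms*, 1997.
18. J. Nederlof, J. Pawlewicz, C. Swennenhuis, K. Węgrzycki. A faster exponential time algorithm for bin packing with a constant number of bins via additive combinatorics. SODA 2021.
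19. V. Jain, A. Sah, M. Sawhney. Anticoncentration versus the number of subset sums. *Advances in Combinatorics*, 2021.
20. L. Chen, C. Jin, R. Williams, H. Wu. Truly low-space Element Distinctness and Subset Sum via pseudorandom hash functions. SODA 2022.
21. X. Lyu, W. Zhu. Time-space tradeoffs for Element Distinctness and Set Intersection via pseudorandomness. arXiv:2210.07534.
22. A. Giannopoulos, E. Milman. $M$-estimates for isotropic convex bodies and their $L_q$-centroid bodies. *Geometric Aspects of Functional Analysis*, 2014.
23. B. Klartag, J. Lehec. Affirmative resolution of Bourgain's slicing problem using Guan's bound. arXiv:2412.15044.
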